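\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,cite}
\usepackage[a4paper,total={6.5in,9in}]{geometry}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\al}{\alpha}
\newcommand{\HB}{H_{\rm BH}}
\newcommand{\HI}{H_{\rm I}}
\newcommand{\M}{\mathfrak M}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Z}{\mathcal Z}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{\textbf{Thermalization in the dissipative Bose-Hubbard model}\\ Arbitrary coupling and arbitrary reservoir bands}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bosons that exchange particles with a structured reservoir need not thermalize. Without interactions, the exact Feynman-Vernon solution shows that a bound state outside the reservoir band stores information forever. We prove that any repulsive on-site interaction removes this memory at every positive temperature. We treat an arbitrary finite connected Bose-Hubbard lattice, with no Born or Markov approximation and no cutoff on the occupation numbers. The coupling may have any nonzero strength, and the band may be arbitrarily narrow and arbitrarily far from resonance. The reduced state always converges in trace norm. Its limit is the mean-force Gibbs state for all initial states if and only if no nontrivial lattice symmetry fixes the contact to the reservoir. Otherwise the system remembers only the expectation values of these symmetries. The proof combines causality with four-wave mixing to extend an input-output relation from the reservoir band to all frequencies.
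\end{abstract}

\section{Introduction}

Optical lattices and superconducting circuits now provide reservoirs with designed band structures. Experiments in both settings have observed excitations that stay bound to an emitter because their energy lies in a gap \cite{Krinner,Houck}. A Markovian description fails in this regime. One would still like to know whether an interacting system attached to such a reservoir reaches thermal equilibrium.

Kordas \emph{et al.} \cite{Kordas} formulated the dynamics of a Bose-Hubbard (BH) chain in a thermal reservoir as a coherent-state Feynman-Vernon path integral. They evaluated it for one non-interacting site in the Markov approximation and found relaxation to the thermal population. They left open the simultaneous treatment of strong non-Markovian coupling and strong interactions.

Here we determine the long-time limit of the reduced dynamics for every repulsive interaction, every coupling strength and every finite connected lattice. We work with the operator dynamics that the path integral represents.

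After discussing earlier work and fixing notation, we state the theorem and give examples in Sec.~\ref{sec:model}. Sec.~\ref{sec:rep} sets up the infinite reservoir. The proof occupies Secs.~\ref{sec:inout} to \ref{sec:limit}, with the central step in Sec.~\ref{sec:window}. Sec.~\ref{sec:sum} is a summary. Two appendices construct the equilibrium state and classify the relevant symmetries.

\subsection{Relaxation in structured reservoirs}

For quadratic Hamiltonians the influence functional can be integrated exactly \cite{Zhang}. Xiong and Zhang \cite{Xiong} showed that such a system forgets its initial state when there are no localized modes, and does not thermalize when there are. At zero temperature, bound states with many excitations also occur for nonlinear impurities \cite{Shi}. The closest work to ours is by Lai, Quei{\ss}er and Schaller \cite{Lai}. Within a perturbative reaction-coordinate treatment they find that weak interactions give a bosonic bound state a finite lifetime.

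Rigorous theorems on return to equilibrium cover finite-level systems at small coupling \cite{JP96,BFS,DJ,DRK}; see \cite{Trush,DJP26} for reviews. They assume a golden-rule condition, so the reservoir must be resonant with transitions of the system. Oscillators have been treated with small bounded anharmonicities \cite{Maassen,Koen}. Arbitrary coupling was reached for classical systems by Jak\v{s}i\'c and Pillet \cite{JP98}. None of these results covers the unbounded BH interaction at strong coupling, or a band that misses every transition frequency. Our theorem covers both.

Several ingredients of the proof are well known. We use asymptotic fields and the input-output relation \cite{HK,GC}, and the boundary uniqueness of analytic functions that underlies the Reeh-Schlieder theorem. Reducing relaxation to a commutant, and the role of symmetries in it, are familiar for Lindblad equations \cite{Frigerio,Buca}.

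\subsection{The Bose-Hubbard model}

Let $\F$ be the Fock space of $M\ge1$ modes $\al_j$, with $n_j=\al_j^\dag\al_j$ and $N=\sum_jn_j$. The Hamiltonian is
\begin{equation}\label{eq:BH}
\HB=\sum_{j,k}h_{jk}\al_j^\dag\al_k+\frac U2\sum_j\al_j^\dag\al_j^\dag\al_j\al_j,\qquad U>0 .
\end{equation}
The matrix $h$ is Hermitian, and the graph of its nonzero off-diagonal entries is connected. For the usual chain, $h_{jj}=\varepsilon_j$ and $h_{j,j\pm1}=-J\neq0$.

For $x\in\mathbb C^M$ we put $\al(x)=\sum_j\bar x_j\al_j$. Products such as $|x|^2y$ are taken entry by entry. Scalar products are antilinear in the first argument, and $P^\#$ stands for either $P$ or $P^\dag$. We shall often use
\begin{equation}\label{eq:comm}
[\al(x),\HB]=\al(hx)+U\sum_j\bar x_j\al_j^\dag\al_j^2 .
\end{equation}
A unitary matrix $u$ is \emph{monomial} if it permutes the sites and multiplies them by phases. Its second quantization $\Gamma(u)$ obeys $\Gamma(u)\al^\#(x)=\al^\#(ux)\Gamma(u)$ and commutes with the interaction.

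\section{The Bose-Hubbard model in a thermal reservoir}\label{sec:model}

The total Hamiltonian is $H=\HB+H_{\rm R}+\HI$, where
\begin{equation}\label{eq:H}
H_{\rm R}=\int_\Sigma dE\,E\,R_E^\dag R_E,\qquad \HI=c^\dag R(\gamma)+R^\dag(\gamma)c,\qquad c=\al(v),
\end{equation}
and $R(f)=\int_\Sigma dE\,\bar f(E)R_E$. The vector $v\ne0$ specifies the contact. This is the model of \cite{Kordas} with a continuum of oscillators and couplings of the product form $v_j\gamma_k$. It includes a contact at one site, and the collective contact $v_j=e^{i\theta_j}$ used there.

The reservoir has inverse temperature $0<\beta<\infty$, chemical potential $\mu$ and occupation $\nu(E)=(e^{\beta(E-\mu)}-1)^{-1}$. We assume that the band $\Sigma$ is a nonempty open subset of $(\mu,\infty)$, that $\gamma$ is continuous and nowhere zero on $\Sigma$, and that
\begin{equation}\label{eq:kappa}
\kappa=\int_\Sigma dE\,|\gamma(E)|^2\,(1+\nu(E))<\infty .
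\end{equation}
Examples are a tight-binding lead, a reservoir with several bands, and Ohmic or sub-Ohmic reservoirs with an exponential cutoff.

The initial state is $\rho_{\rm S}(0)\otimes(\text{thermal reservoir})$, with any density matrix $\rho_{\rm S}(0)$. More generally it may be any normal state of the representation in Sec.~\ref{sec:rep}, which allows initial correlations. We write $\rho_{\rm S}(t)$ for the exact reduced state.

The coupled system has an equilibrium state $\omega$, which Appendix~\ref{app:kms} constructs by a series converging at all couplings. Its reduced density matrix $\rho_\beta$ is the mean-force Gibbs state, formally proportional to $\Tr_{\rm R}\,e^{-\beta(H-\mu N_{\rm tot})}$. Finally let
\begin{equation}
G=\{u\ \text{monomial unitary}:\ uh=hu,\ uv=v\},\qquad \Z={\rm span}\{\Gamma(u):u\in G\}.
\end{equation}
The group $G$ is finite, because on a connected lattice the permutation determines the phases.

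\begin{theorem}
Under the above assumptions, for every initial state,
\begin{equation}\label{eq:main}
\lim_{t\to\infty}\|\rho_{\rm S}(t)-\rho_\beta D\|_1=0,
\end{equation}
where $D$ is the unique element of $\Z$ satisfying
\begin{equation}\label{eq:D}
\Tr[\rho_\beta D\,\Gamma(u)]=\Tr[\rho_{\rm S}(0)\Gamma(u)]\qquad\text{for all }u\in G .
\end{equation}
In particular, all initial states relax to $\rho_\beta$ if and only if $G=\{1\}$.
\end{theorem}

\subsection{A bosonic quantum dot outside the band}

Take $M=1$, $v=1$, a bounded band, and an on-site energy $\varepsilon>\sup\Sigma$. Every transition frequency $\varepsilon+Un$ then lies above the band, so all golden-rule rates vanish. The one-particle problem has a bound state at the energy $E_b>\varepsilon$ solving
\begin{equation}
E_b-\varepsilon=\int_\Sigma dE\,\frac{|\gamma(E)|^2}{E_b-E}.
\end{equation}
For $U=0$ a nonzero initial amplitude $\la\al\ra$ keeps a component oscillating at $E_b$, at any temperature. If the reservoir is empty, a single particle in the bound state stays there for any $U$. Thus neither $U>0$ nor $\beta<\infty$ can be dropped.

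When both hold, the theorem gives $\rho_{\rm S}(t)\to\rho_\beta$. Physically, a particle can leave the dot while many thermal particles scatter within the band and share the excess energy. The proof does not need the rates of these processes.

\subsection{Chains and the triple well}

For a chain coupled at one end, $G$ is trivial. Such a chain therefore thermalizes for all lengths and all on-site energies.

The same holds for a uniform chain coupled at any site other than its centre. For instance, let $M=5$ with the contact at site 2. The normal mode $\sin(\pi j/2)$ vanishes at the contact, so it is dark for $U=0$. It leaves no memory for $U>0$.

For the symmetric triple well coupled at its middle site, the geometry used in \cite{Kordas} to create breather superpositions, $G$ is generated by the reflection. With the parity projections $P_\pm$ we obtain
\begin{equation}
\rho_{\rm S}(t)\longrightarrow\sum_\pm\Tr[P_\pm\rho_{\rm S}(0)]\,\frac{\rho_\beta P_\pm}{\Tr[\rho_\beta P_\pm]} .
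\end{equation}
A condensate of $N_0$ atoms in the mode $(1,0,-1)/\sqrt2$ has parity $(-1)^{N_0}$. Its final state records whether $N_0$ was even or odd, and nothing else.

\section{The thermal representation}\label{sec:rep}

We measure energies from $\mu$, that is, we set $\mu=0$. This conjugates $\rho_{\rm S}(t)$ by $e^{i\mu tN}$. It does not affect (\ref{eq:main}), since $\rho_\beta D$ will commute with $N$.

We use the Araki-Woods representation \cite{AW}. The Hilbert space is the tensor product of the Hilbert-Schmidt operators on $\F$ with the Fock space over $L^2(\Sigma)\oplus L^2(\Sigma)$. System operators act by left multiplication. With $A_1,A_2$ the annihilation operators of the two copies,
\begin{equation}
R(f)=A_1(\sqrt{1+\nu}\,f)+A_2^\dag(\sqrt\nu\,\bar f),\qquad f\in\mathfrak f=L^2(\Sigma,(1+\nu)dE).
\end{equation}
The vacuum $\Omega_{\rm R}$ represents the thermal reservoir. The Weyl operators $W(f)=e^{i(R(f)+R^\dag(f))}$ generate a factor $\M_{\rm R}$. The observables form the factor $\M=B(\F)\otimes\M_{\rm R}$, with commutant $\M'$ and modular conjugation $\Theta$. Weak limits in $\M$ are understood in the $\sigma$-weak topology.

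The generator of the dynamics is
\begin{equation}
L=L_0+\HI-\Theta\HI\Theta,\qquad L_0=[\HB,\,\cdot\,]+d\Gamma(E\oplus-E).
\end{equation}
Let $\N$ be one plus the total number of quanta, counting the left and right system numbers and both reservoir copies. Let $\mathcal C$ consist of the vectors in ${\rm Dom}\,L_0$ with bounded $\N$. Appendix~\ref{app:kms} proves the following facts.

\begin{lemma}\label{lem:kms}
(a) $L$ is essentially self-adjoint on $\mathcal C$. The maps $\tau_t(X)=e^{itL}Xe^{-itL}$ preserve $\M$, and
\begin{equation}\label{eq:growth}
\|\N^ke^{itL}\psi\|\le e^{C_k|t|}\|\N^k\psi\|,\qquad k=1,2,\dots
\end{equation}
(b) There is a cyclic and separating unit vector $\Omega\in\bigcap_k{\rm Dom}\,\N^k$ with $L\Omega=0$. The state $\omega=\la\Omega,\cdot\,\Omega\ra$ is a gauge-invariant $\beta$-KMS state for $\tau$.
\end{lemma}

\subsection{Unbounded observables}

We work on the dense domain $\D=\M'\Omega$, which is invariant under $e^{itL}$. The fields $\al^\#(x)$ and $R^\#(f)$ are affiliated with $\M$. They preserve $\bigcap_k{\rm Dom}\,\N^k$, as does $e^{itL}$. Hence any polynomial $P$ in the fields at arbitrary times is defined on $\D$, and $Py'\Omega=y'P\Omega$ for $y'\in\M'$. In particular, $P(t)=e^{itL}Pe^{-itL}$ satisfies
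\begin{equation}\label{eq:unif}
\|P(t)y'\Omega\|\le\|y'\|\,\|P\Omega\|\qquad\text{for all }t .
\end{equation}
Positive temperature is what makes this uniform bound available on a dense set.

The Heisenberg equations hold on $\D$. Indeed, let $P$ be a polynomial in the system modes, or $R^\#(f)$ with $f$ of compact support. Then $P^\dag$ preserves $\mathcal C$. Since $L\Omega=0$, the commutation relations give $\la L\psi,P\Omega\ra=\la\psi,[H,P]\Omega\ra$ for $\psi\in\mathcal C$. Thus $LP\Omega=[H,P]\Omega$, and $P(t)y'\Omega=y'e^{itL}P\Omega$ is continuously differentiable with the expected derivative.

If $P$ and $P^\dag$ are defined on $\D$, we say that $P$ \emph{commutes} with $X\in\M$ when
\begin{equation}\label{eq:weak}
\la P^\dag\xi,X\eta\ra=\la\xi,XP\eta\ra\qquad\text{for all }\xi,\eta\in\D .
\end{equation}
We call an element of $\M$ \emph{smooth} if it is a Gaussian average
\begin{equation}\label{eq:gauss}
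X_n=\sqrt{n/\pi}\int dt\,e^{-nt^2}\tau_t(X),\qquad X\in\M .
\end{equation}
These averages converge weakly to $X$. They are entire analytic for $\tau$, which is the modular group of $\omega$ up to a rescaling of time \cite{BR}. Therefore $X_n\Omega\in\M'\Omega$, and $X_n$ and $X_n^\dag$ preserve $\D$. For smooth $X$, condition (\ref{eq:weak}) is equivalent to $PX=XP$ on $\D$, and also to $P^\dag X^\dag=X^\dag P^\dag$ on $\D$.

\begin{lemma}\label{lem:core}
Let $T=\al(x)+\al^\dag(x)+R(f)+R^\dag(f)$. If $T$ commutes with $X\in\M$ in the sense of (\ref{eq:weak}), then $X$ commutes with $e^{iT}$.
\end{lemma}

\begin{proof}
It suffices to show that $\D$ is a core for $T$. The Weyl operator $W=e^{isT}$ preserves ${\rm Dom}\,\N$. Its Gaussian averages give vectors $W_n\Omega\in\D$ that converge to $W\Omega$, and $\|\N W_n\Omega\|$ is bounded by (\ref{eq:growth}). They therefore converge in the graph norm of $\N^{1/2}$, hence in that of $T$. So the graph closure of $\D$ contains all vectors $y'e^{isT}\Omega=e^{isT}y'\Omega$. These span a dense subspace of ${\rm Dom}\,T$ invariant under $e^{isT}$, and such a subspace is a core.
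\end{proof}

\section{The incoming and outgoing fields}\label{sec:inout}

Write $\check\chi(t)=\int dE\,e^{iEt}\chi(E)$. Let $\mathfrak t$ be the set of $f$ with $\bar f\gamma\in C_c^\infty(\Sigma)$. It is dense in $\mathfrak f$, because $\gamma$ is continuous and has no zeros. For $f\in\mathfrak t$ put $f_t=e^{-iEt}f$. Then $F(t)=\la f_t,\gamma\ra$ is the Schwartz function $\check\chi$ with $\chi=\bar f\gamma$. The Heisenberg equation reads
\begin{equation}
\frac d{dt}\tau_t(R(f_t))=-iF(t)c(t).
\end{equation}
By (\ref{eq:unif}), the limits $R_\pm(f)=\lim_{t\to\pm\infty}\tau_t(R(f_t))$ exist on $\D$, as do their adjoints. They satisfy
\begin{align}
R_-(f)&=\tau_t(R(f_t))+i\int_{-\infty}^tds\,F(s)c(s),\label{eq:in}\\
R_+(f)-R_-(f)&=-i\int_{-\infty}^\infty ds\,F(s)c(s).\label{eq:io}
\end{align}

Let $\Y$ be the set of elements of $\M$ that commute with all $R_\pm^\#(f)$, $f\in\mathfrak t$. It is a weakly closed linear space and is closed under adjoints. It is $\tau$-invariant, since $\tau_t(R_\pm(f))=R_\pm(f_{-t})$. Hence it contains the Gaussian averages of its elements.

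\begin{lemma}\label{lem:limit}
For $X\in\M$, every weak limit point of $\tau_t(X)$ as $t\to+\infty$ belongs to $\Y$.
\end{lemma}

\begin{proof}
Fix $P=R_-(f)$, $\xi=y'\Omega$ and $\eta=z'\Omega$. Consider the weakly continuous functional
\begin{equation}
\lambda(X)=\la P^\dag\xi,X\eta\ra-\la\xi,XP\eta\ra=\la P^\dag\xi,z'X\Omega\ra-\la y'X^\dag\Omega,P\eta\ra .
\end{equation}
It is bounded in the norm $\|X\|_\omega^2=\omega(X^\dag X+XX^\dag)$. On the Hilbert space completion of $\M$ in this norm, $\tau_t$ is a unitary group and $\lambda=\la\zeta,\cdot\,\ra_\omega$ for some vector $\zeta$.

First take $X=A\otimes W(f')$ with $A$ bounded. Then $[R(f_t),X]=i\la f_t,f'\ra X$. Equations (\ref{eq:in}) and (\ref{eq:unif}) give
\begin{equation}
|\lambda(\tau_tX)|\le C|\la f_t,f'\ra|+C\int_{-\infty}^tds\,|F(s)|\longrightarrow0\qquad(t\to-\infty),
\end{equation}
by the Riemann-Lebesgue lemma. These $X$ span a strongly dense $*$-algebra, which is dense for $\|\cdot\|_\omega$. So $\la\zeta,\tau_t\psi\ra_\omega\to0$ as $t\to-\infty$ for every $\psi$.

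Unitarity reverses the direction of time. For fixed $s$,
\begin{equation}
\la\zeta,\tau_t\tau_s\zeta\ra_\omega=\overline{\la\zeta,\tau_{-t-s}\zeta\ra_\omega}\longrightarrow0\qquad(t\to+\infty).
\end{equation}
Thus $\la\zeta,\tau_t\psi\ra_\omega\to0$ as $t\to+\infty$ for $\psi$ in the closed span of the $\tau_s\zeta$. For $\psi$ orthogonal to this span the expression is zero. Hence $\lambda(\tau_tX)\to0$ as $t\to+\infty$ for all $X$, and $\lambda$ vanishes on every limit point.

For $R_+(f)$ the first estimate applies directly at $t\to+\infty$, with the integral taken over $[t,\infty)$. The adjoints are treated identically.
\end{proof}

\section{The frequency windows}\label{sec:window}

Throughout this section $X$ is a fixed smooth element of $\Y$. We show that it commutes with $c(t)$ for all $t$.

Let $Q$ be a polynomial in the system modes. Call an open set $S\subset\mathbb R$ a \emph{window} of $Q$ if
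\begin{equation}
Q[\chi]=\int dt\,\check\chi(t)Q(t)
\end{equation}
commutes with $X$ for every $\chi\in C_c^\infty(S)$. A union of windows is a window, by a partition of unity. The polynomials with a given window form a linear space containing the constants. By (\ref{eq:io}), the band $\Sigma$ is a window of $c$.

The derivative $\dot c=i[H,c]$ contains the reservoir only through the term $-i\|v\|^2R(\gamma)$. Therefore $[\dot c^\#,Q]$ is again a polynomial in the system modes.

\begin{lemma}\label{lem:window}
Let $S$ be a window of $Q$. Then $S+\Sigma$ is a window of $[c,Q]$ and $[\dot c,Q]$, and $S-\Sigma$ is a window of $[c^\dag,Q]$ and $[\dot c^\dag,Q]$.
\end{lemma}

\begin{proof}
Fix $\xi,\eta\in\D$. We write the matrix element of $[X,[P_1,P_2]]$ in a form that uses only one unbounded operator on each vector:
\begin{equation}
\ell(P_1,P_2)=\la P_1^\dag X^\dag\xi,P_2\eta\ra-\la P_2^\dag X^\dag\xi,P_1\eta\ra-\la P_1^\dag\xi,P_2X\eta\ra+\la P_2^\dag\xi,P_1X\eta\ra .
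\end{equation}
If both $P_1$ and $P_2$ commute with $X$, the first term cancels the third and the second cancels the fourth. So $\ell(R_-(f),Q[\chi])=0$ for $f\in\mathfrak t$ and $\chi\in C_c^\infty(S)$.

At each time $t$ in the integral defining $Q[\chi]$, insert (\ref{eq:in}). The reservoir operator $\tau_t(R(f_t))$ commutes with $Q(t)$ and drops out. We are left with
\begin{equation}\label{eq:ret}
\int dt\int_{-\infty}^tds\,\check\chi(t)F(s)K(t,s)=0,\qquad K(t,s)=\ell(c(s),Q(t)).
\end{equation}
By (\ref{eq:unif}), $K$ and $\partial_sK$ are bounded and continuous. Here $F$ is the transform of an arbitrary element of $C_c^\infty(\Sigma)$, and product functions span a dense subspace of $C_c^\infty(S\times\Sigma)$. So (\ref{eq:ret}) says that the distribution
\begin{equation}\label{eq:dist}
\widetilde K(E',E)=\int dt\int_{-\infty}^tds\,e^{iE't+iEs}K(t,s)
\end{equation}
vanishes on $S\times\Sigma$.

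Choose $E_0'\in S$ and $E_0\in\Sigma$, and $\delta>0$ such that their $2\delta$-neighbourhoods lie in $S$ and $\Sigma$. Let $\chi_1,\chi_2$ be test functions supported within $\delta$ of $E_0'+E_0$ and $E_0$, respectively. Then $\chi_1(E'+E)\chi_2(E)$ is supported in $S\times\Sigma$. Testing (\ref{eq:dist}) with it and putting $r=t-s$ gives
\begin{equation}
\int_0^\infty dr\,\check\chi_2(-r)\phi(r)=0,\qquad\phi(r)=\int dt\,\check\chi_1(t)K(t,t-r).
\end{equation}
Thus the bounded function $\phi\,1_{r\ge0}$ has a Fourier transform that vanishes on an interval.

This forces $\phi(r)=0$ for $r\ge0$. To see it, multiply by $\check\chi_3$, where $\chi_3\neq0$ is a test function supported very close to zero. The product is square integrable and supported on a half-line, and its Fourier transform still vanishes on an interval. By the Paley-Wiener theorem that transform is the boundary value of a Hardy function. A Hardy function whose boundary value vanishes on an interval is zero. Since $\check\chi_3$ has only isolated zeros and $\phi$ is continuous, the claim follows.

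In particular $\phi(0)=\phi'(0)=0$. As $\xi$ and $\eta$ were arbitrary, $[c,Q][\chi_1]$ and $[\dot c,Q][\chi_1]$ commute with $X$. The neighbourhoods of the points $E_0'+E_0$ cover $S+\Sigma$, which proves the first statement. The second follows in the same way from $R_-^\dag(f)$, for which $\bar F$ has its frequencies in $-\Sigma$.
\end{proof}

\subsection{Widening the window by four-wave mixing}

The interaction now lets us return to a linear mode with a larger window. From (\ref{eq:comm}),
\begin{equation}\label{eq:fwm}
[\dot c^\dag,\al(x)]=-i\la x,hv\ra-2iU\sum_j\bar x_jv_jn_j,\qquad
\Big[c,\sum_j\bar x_jv_jn_j\Big]=\al(|v|^2x).
\end{equation}
Since $U\neq0$, two applications of Lemma~\ref{lem:window} give
\begin{equation}\label{eq:step}
S\text{ is a window of }\al(x)\quad\Longrightarrow\quad S-\Sigma+\Sigma\text{ is a window of }\al(|v|^2x).
\end{equation}
The set $\Sigma-\Sigma$ contains an interval $(-w,w)$ with $w>0$. Starting from $x=v$ and $S=\Sigma$, we find that $\Sigma+(-kw,kw)$ is a window of $\al(|v|^{2l}v)$ whenever $l\ge k\geq1$.

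For each $k$, choose a polynomial $p$ with $z^kp(z)=1$ at all nonzero values $z=|v_j|^2$. Then $v=|v|^{2k}p(|v|^2)v$, so $\Sigma+(-kw,kw)$ is a window of $c$ itself. Taking the union over $k$, the whole real line is a window of $c$. A bounded continuous function with vanishing Fourier transform is zero, so $c(t)$ commutes with $X$ for every $t$. Applying the same argument to $X^\dag$, we conclude that
\begin{equation}\label{eq:ccomm}
\text{every smooth }X\in\Y\text{ commutes with }c(t)\text{ and }c^\dag(t)\text{ for all }t .
\end{equation}

\section{The long-time limit}\label{sec:limit}

The reservoir can now be eliminated. Let $X\in\Y$ be smooth. By (\ref{eq:ccomm}) and (\ref{eq:in}) at $t=0$, it commutes with $R^\#(f)$ for all $f\in\mathfrak t$. By Lemma~\ref{lem:core} and the density of $\mathfrak t$, it commutes with $\M_{\rm R}$. As $\M_{\rm R}$ is a factor, $X$ is a system operator. By Lemma~\ref{lem:core} it also commutes with the Weyl operators of the mode $c$. The same statements hold for $X_t=\tau_t(X)$.

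Let $\psi_1,\psi_2$ be eigenvectors of $\HB$ with definite particle numbers and energies $E_1,E_2$. Put $\Psi_i=|\psi_i\ra\la0|\otimes\Omega_{\rm R}$. Then $(L-E_i)\Psi_i$ contains exactly one reservoir quantum, while $X_t$ does not act on the reservoir. Differentiating $\la\Psi_1,X_t\Psi_2\ra$ therefore gives
\begin{equation}
\frac d{dt}\la\psi_1,X_t\psi_2\ra=i(E_1-E_2)\la\psi_1,X_t\psi_2\ra .
\end{equation}
Hence $X_t=e^{it\HB}Xe^{-it\HB}$. What remains is a question about the isolated lattice, answered in Appendix~\ref{app:sym}.

\begin{lemma}\label{lem:sym}
If $X\in B(\F)$ and $e^{it\HB}Xe^{-it\HB}$ commutes with the Weyl operators of $c$ for all $t$, then $X\in\Z$.
\end{lemma}

We can now prove the theorem. All smooth elements of $\Y$ lie in the finite-dimensional space $\Z$, so $\Y\subset\Z$ by (\ref{eq:gauss}). Each $Z\in\Z$ commutes with $\HB$ and $c^\#$ and preserves $\mathcal C$, so $\tau_t(Z)=Z$.

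Let $\varphi$ be the initial state. Since $\omega$ is faithful, the pairing $(D,Z)\mapsto\omega(DZ)$ is nondegenerate on the $*$-algebra $\Z$. There is thus a unique $D\in\Z$ with $\omega(DZ)=\varphi(Z)$ for all $Z\in\Z$. This is condition (\ref{eq:D}).

Take any $X\in\M$ and any weak limit point $Y$ of $\tau_t(X)$. Lemma~\ref{lem:limit} gives $Y\in\Z$. Moreover $\omega(D\tau_t(X))=\omega(DX)$ for all $t$. Therefore $\varphi(Y)=\omega(DY)=\omega(DX)$, independently of the limit point. Bounded sets of $\M$ are relatively weakly compact, so
\begin{equation}\label{eq:full}
\lim_{t\to\infty}\varphi(\tau_t(X))=\omega(DX)\qquad\text{for all }X\in\M .
\end{equation}
For system observables this says that $\rho_{\rm S}(t)$ converges weakly to $\rho_\beta D$, which is consequently a density matrix. Weak convergence of density matrices to a density matrix implies convergence in trace norm \cite{DellA}. This proves (\ref{eq:main}).

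If $G=\{1\}$, then $D=1$. Otherwise some $\Gamma(u)$ is conserved and is not a multiple of the identity, so the limit depends on the initial state. This completes the proof.\hfill$\square$

Equation (\ref{eq:full}) is stronger than (\ref{eq:main}). It also covers reservoir observables and products of bounded observables at different times, in the frame rotating at $\mu$.

\section{Summary}\label{sec:sum}

We have determined the final state of a finite repulsive BH lattice that exchanges particles with a thermal reservoir through one contact mode. No parameter has to be small and no resonance condition is required. Bound states and dark modes of the linear problem leave no permanent memory. The only obstruction to thermalization is a lattice symmetry that fixes the contact.

The argument gives no relaxation rate. For a narrow, far-detuned band we expect very slow relaxation, since many thermal particles must take part in each decay. The proof also relies on an equilibrium state, so it does not cover transport between reservoirs at different temperatures or chemical potentials.

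\appendix
\section{The equilibrium state}\label{app:kms}

We prove Lemma~\ref{lem:kms} by an imaginary-time expansion of the type used in \cite{BFS}. Put $\Omega_0=e^{-\beta\HB/2}\otimes\Omega_{\rm R}$.

We use the following results of \cite[Secs.~3 and 5]{DJP03}. Let $V$ be self-adjoint and affiliated with $\M$. Suppose that $L_0+V$ and $L_V=L_0+V-\Theta V\Theta$ are essentially self-adjoint on the intersections of the domains of their terms. Then $L_V$ implements a dynamics on $\M$. If also $\Omega_0\in{\rm Dom}\,e^{-\beta V/2}$, then $e^{-\beta(L_0+V)/2}\Omega_0$ exists, lies in the natural cone, is annihilated by $L_V$, and defines a $\beta$-KMS state.

We take $V=\HI$, or $V=V_m$, obtained from $\HI$ by replacing $c$ with the bounded operator $c\,1_{N\le m}$. Both are self-adjoint and affiliated with $\M$: the first generates a beam splitter between two modes, and the second couples one mode linearly to a finite matrix.

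\paragraph{The dynamics.}
Let $B=V$ or $B=V-\Theta V\Theta$. It is $\N$-bounded and changes $\N$ by at most two, whereas $L_0$ commutes with $\N$. Put $\Pi_n=1_{\N\le n}$. Suppose that $\psi$ is an eigenvector of the adjoint of $(L_0+B)|_{\mathcal C}$ with eigenvalue $\pm i$. Then $\Pi_n\psi\in{\rm Dom}\,L_0$ and
\[
L_0\Pi_n\psi+\Pi_nB\Pi_{n+2}\psi=\pm i\Pi_n\psi .
\]
The imaginary part of the scalar product with $\Pi_n\psi$ gives
\begin{equation}
\|\Pi_n\psi\|^2\le Cn\,\|(\Pi_{n+2}-\Pi_{n-2})\psi\|^2 .
\end{equation}
The squared norms on the right are summable, so the right side tends to zero along a subsequence. Hence $\psi=0$, which proves essential self-adjointness.

For $B_n=\Pi_nB\Pi_n$ we have $|\la\psi,[B_n,\N^{2k}]\psi\ra|\le2C_k\|\N^k\psi\|^2$, uniformly in $n$. Gronwall's inequality gives (\ref{eq:growth}) for $L_0+B_n$. These operators converge on the core $\mathcal C$, so their unitary groups converge strongly and the bound passes to the limit. This proves (a).

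\paragraph{The expansion.}
Consider the series $\sum_n\Omega^{(n)}$, where
\begin{equation}\label{eq:dyson}
\Omega^{(n)}=(-1)^n\int_{\substack{t_i\ge0\\t_0+\dots+t_n=\beta/2}}dt_1\cdots dt_n\;e^{-t_0L_0}Ve^{-t_1L_0}\cdots Ve^{-t_nL_0}\Omega_0 .
\end{equation}
The integrand is a sum of $2^n$ tensor products of a system factor and a reservoir vector.

By Wick's theorem, the squared norm of the reservoir vector is a sum of at most $n!$ products of $n$ contractions. Each contraction is $\int|\gamma|^2(1+\nu)e^{-sE}dE$ or $\int|\gamma|^2\nu e^{sE}dE$ with $0\le s\le\beta$, and is at most $\kappa$. The norm is thus at most $\kappa^{n/2}\sqrt{n!}$.

The system factor is
\[
e^{-t_0\HB}c^\#e^{-t_1\HB}\cdots c^\#e^{-t_n\HB}.
\]
Adding a constant to $\HB$ only rescales the series, so we may assume $\HB\ge b(N+1)^2$ with $b>0$. Split each exponential into three equal factors, used as follows.

The first factor controls the adjacent field, through $\|c^\#e^{-t\HB/3}\|\le Ct^{-1/4}$.

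The second factors enter H\"older's inequality with Schatten exponents $\beta/t_i$. Their reciprocals add up to $1/2$, so they contribute $(\Tr\,e^{-\beta\HB/3})^{1/2}$ to the Hilbert-Schmidt norm.

The third factor at the largest $t_i$, which is at least $\beta/(2n+2)$, controls a weight $\N^k$. If $N$ is the particle number at that position, then $\N\le3(n+1)(N+1)$ on the resulting vector. Also $\|(N+1)^ke^{-t_i\HB/3}\|\le C_k(n+1)^{k/2}$. The other third factors are contractions.

Integrating $\prod_{i=1}^nt_i^{-1/4}$ over the simplex, we obtain
\begin{equation}\label{eq:bound}
\|\N^k\Omega^{(n)}\|\le C_k(n+1)^{2k}\,C^n\frac{\sqrt{n!}}{(3n/4)!},
\end{equation}
where the last factorial is defined by the gamma function. This is summable for every $C$. The bound holds for $\HI$ and uniformly for all $V_m$. Let $\widetilde\Omega$ and $\Omega_m$ be the corresponding sums. Then $\widetilde\Omega\in\bigcap_k{\rm Dom}\,\N^k$, and $\Omega_m\to\widetilde\Omega$ by dominated convergence.

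\paragraph{The KMS property.}
For $V_m$, replace the total time $\beta/2$ in (\ref{eq:dyson}) by a complex $z$ with $0\le{\rm Re}\,z\le\beta/2$. The same Wick and H\"older estimates, now with bounded system operators, bound the terms by $C(C_m|z|)^n/\sqrt{n!}$. The sum is continuous on the strip and analytic inside. On the imaginary axis it is the interaction-picture series for $e^{-z(L_0+V_m)}\Omega_0$. By the spectral theorem, $\Omega_m=e^{-\beta(L_0+V_m)/2}\Omega_0$.

Moreover $\|V_m^n\Omega_0\|\le C\,C_m^n\sqrt{n!}$, so $\Omega_0\in{\rm Dom}\,e^{-\beta V_m/2}$. The quoted theorem shows that $\Omega_m$ is a KMS vector for $L_{V_m}$. Jensen's inequality gives $\la\Omega_0,\Omega_m\ra\ge\|\Omega_0\|^2$, so $\widetilde\Omega\ne0$. Put $\Omega=\widetilde\Omega/\|\widetilde\Omega\|$.

Since $L_{V_m}\to L$ on $\mathcal C$, the unitary groups converge strongly and $L\Omega=0$. The KMS condition can be written as
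\begin{equation}
\int dt\,\check\chi(t)\,\omega(X\tau_t(Y))=\int dt\,\check\chi(t+i\beta)\,\omega(\tau_t(Y)X),\qquad\chi\in C_c^\infty(\mathbb R),
\end{equation}
and in this form it passes to the limit. A normal KMS state on a factor is faithful, and a separating vector in the natural cone is cyclic \cite{BR}. Finally, each term of (\ref{eq:dyson}) is gauge invariant. This proves (b).

\section{A symmetry criterion}\label{app:sym}

We prove Lemma~\ref{lem:sym} by enlarging, step by step, a set of sites on which the action of $X$ is known. Two familiar ideas enter. One cubic term together with the quadratic ones generates all polynomials in a mode \cite{LB}. The commutant of the symmetric tensors is spanned by permutations, as in Schur-Weyl duality.

Operators in this appendix map the space $\F_0$ of finite-particle vectors to itself. We need one independence property. If $u_1,\dots,u_r$ are distinct unitaries and $B_i$ are polynomials in the modes, then
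\begin{equation}\label{eq:indep}
\sum_i\Gamma(u_i)B_i=0\quad\Longrightarrow\quad B_1=\dots=B_r=0 .
\end{equation}
Indeed, the matrix element between unnormalized coherent states is $\sum_ip_i(\bar w,z)e^{\la w,u_iz\ra}$, where the polynomial $p_i$ determines $B_i$. For generic $z$ the exponents are distinct linear functions of $\bar w$, and such exponentials are independent over the polynomials. Taking matrix elements extends (\ref{eq:indep}) to polynomials whose coefficients are operators on further modes that the $u_i$ do not affect.

For the induction we compare two Hamiltonians $H_1,H_2$ of the form (\ref{eq:BH}), with the same $U$ and with connected matrices $h_1,h_2$. Let $\mathcal S\ne0$ be a linear space of operators invariant under $Y\mapsto H_2Y-YH_1$. For polynomials $B,B'$, write $B\sim B'$ if $YB=B'Y$ for all $Y\in\mathcal S$. This relation respects sums and products, and two related constants are equal. The invariance of $\mathcal S$ gives
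\begin{equation}
B\sim B'\quad\Longrightarrow\quad[B,H_1]\sim[B',H_2].
\end{equation}
Write $x\approx x'$ if both $\al(x)\sim\al(x')$ and $\al^\dag(x)\sim\al^\dag(x')$. Let $\Lambda$ be a set of sites whose basis vectors satisfy $e_j\approx e_j$.

\emph{Claim.} Suppose that $\Lambda\neq\emptyset$, or that $x\approx x'$ for some $x\ne0$. Then every $Y\in\mathcal S$ is a linear combination of operators $\Gamma(u)$, with $u$ monomial and $\Gamma(u)H_1=H_2\Gamma(u)$.

We use downward induction on $|\Lambda|$. If $\Lambda$ contains all sites, each $Y\in\mathcal S$ commutes with all $\al_j^\#$ and is a scalar. Then $H_2-H_1\in\mathcal S$ is a scalar that vanishes on the vacuum, and the claim holds. Otherwise we proceed in four steps.

\paragraph{A mode outside $\Lambda$.}
There are vectors $x\approx x'$ vanishing on $\Lambda$, with $x\neq0$. For empty $\Lambda$ this is assumed. Otherwise choose $j\in\Lambda$ with a neighbour outside $\Lambda$ in the graph of $h_1$. The cubic term at site $j$ is related to itself, so (\ref{eq:comm}) gives $h_1e_j\approx h_2e_j$. Commutators with $\al_k^\dag$, $k\in\Lambda$, show that these two vectors agree on $\Lambda$. Subtracting the common part gives $x$ and $x'$.

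\paragraph{Reduction to constant modulus.}
We have
\[
[[\al(x),H_1],\al^\dag(x)]=\la h_1x,x\ra+2U\sum_j|x_j|^2n_j,
\]
and likewise for $x'$ and $H_2$. A further commutator shows that $y\approx y'$ implies $|x|^2y\approx|x'|^2y'$. Hence $p(|x|^2)x\approx p(|x'|^2)x'$ for every polynomial $p$.

Choose $p$ to select one nonzero value of $|x_j|$ and rescale it to one. We get $q\approx q'$, where $q$ and $q'$ have entries of modulus one on sets $\Delta\neq\emptyset$ and $\Delta'$ and vanish elsewhere. Both sets are disjoint from $\Lambda$. The commutator $[\al(q),\al^\dag(q)]$ shows that $|\Delta|=|\Delta'|=m$.

Choose a monomial $u_0$ that is the identity on $\Lambda$ and maps $q$ to $q'$. Replace $\mathcal S$ by $\Gamma(u_0)^{-1}\mathcal S$ and $H_2$ by $\Gamma(u_0)^{-1}H_2\Gamma(u_0)$. We may then assume $q\approx q$.

\paragraph{Symmetric polynomials on $\Delta$.}
For a polynomial $P$ in one mode $a,a^\dag$, let $P_j$ be its copy with $a=\bar q_j\al_j$, and put $s(P)=\sum_{j\in\Delta}P_j$. The $P$ with $s(P)\sim s(P)$ form a Lie algebra $\mathfrak l$, which contains $1$, $a$ and $a^\dag$. Let
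\[
T_i=[\al(q),H_i]=\al(h_iq)+Us(a^\dag a^2).
\]
Then $T_1\sim T_2$, and for both $i$,
\begin{equation}
[s(a),T_i]=Us(a^2),\qquad[s(a^2),T_i]=2Us(a^3).
\end{equation}
So $a^2,a^3\in\mathfrak l$. In the same way $a^{\dag2}\in\mathfrak l$.

Homogeneous polynomials of degree $d$ in $z,\bar z$ form an irreducible module under Poisson brackets with $z^2$ and $\bar z^2$. Thus, if one nonzero leading symbol of degree $d$ occurs in $\mathfrak l$, all of them do. For $d\geq1$ the bracket $\{z^3,\bar z^d\}\neq0$ then supplies degree $d+1$. By induction $\mathfrak l$ contains every polynomial. Newton's identities express $\prod_{j\in\Delta}P_j$ through the $s(P^k)$, so this product also commutes with every $Y\in\mathcal S$.

\paragraph{Decomposition into permutations.}
Let $|\delta\ra$ be the Fock state with occupations $0,1,\dots,m-1$ in the modes $\bar q_j\al_j$, $j\in\Delta$. Let $\pi$ run over the operators permuting these modes. Each $\pi$ is the second quantization of a monomial unitary. Since $Y$ commutes with all $s((a^\dag a)^k)$, it preserves the multiset of occupations on $\Delta$. Hence
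\[
Y(|\delta\ra\otimes\psi)=\sum_\pi\pi|\delta\ra\otimes Y_\pi\psi,
\]
with operators $Y_\pi$ on the remaining sites.

A one-mode polynomial can map $|0\ra,\dots,|m-1\ra$ to arbitrarily prescribed number states. So every Fock state on $\Delta$ has the form $\prod_jP_j|\delta\ra$. This product commutes with $Y$ and with each $\pi$, and therefore $Y=\sum_\pi\pi Y_\pi$ on all of $\F_0$. It follows that
\begin{equation}
H_2Y-YH_1=\sum_\pi\pi\big(\pi^{-1}H_2\pi\,Y_\pi-Y_\pi H_1\big).
\end{equation}
The left side lies in $\mathcal S$ and has a decomposition of the same kind as $Y$. By (\ref{eq:indep}), its $\pi$-component is the bracket on the right. Hence $\mathcal S_\pi=\{Y_\pi:Y\in\mathcal S\}$ is an invariant space for the pair $H_1$, $\pi^{-1}H_2\pi$. Its elements commute with the modes on $\Delta$. By uniqueness of the decomposition they also commute with those on $\Lambda$. The induction hypothesis, with $\Lambda\cup\Delta$, applies to each nonzero $\mathcal S_\pi$ and proves the claim.

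\medskip
To deduce Lemma~\ref{lem:sym}, let $X^{(d)}$ be the part of $X$ that changes $N$ by $d$. It maps $\F_0$ to itself. Taking matrix elements between number sectors shows that $e^{it\HB}X^{(d)}e^{-it\HB}$ commutes with $c^\#$ on $\F_0$. The sectors are finite dimensional, so we may differentiate in $t$. Thus $X^{(d)}$ and its iterated commutators with $\HB$ span a space $\mathcal S$ as above, with $H_1=H_2=\HB$ and $v\approx v$.

By the claim, $X^{(d)}$ is a finite sum $\sum_ub_u\Gamma(u)$ over monomial $u$ commuting with $h$. In particular $X^{(d)}=0$ for $d\ne0$. The equation $[X,c^\dag]=0$ now reads
\[
\sum_ub_u\Gamma(u)\,\al^\dag(v-u^{-1}v)=0 .
\]
By (\ref{eq:indep}), $uv=v$ whenever $b_u\ne0$. Hence $X\in\Z$.\hfill$\square$

\end{document}
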